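\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\bH}{\mathbb H}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\Kn}{\mathrm{Kn}}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator*{\esssup}{ess\,sup}

\title[Wakes and a Liouville theorem for subsonic plane flows]
{Wakes and a Liouville theorem for steady subsonic plane flows of the
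Boltzmann and Navier--Stokes--Fourier equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the far field of steady plane gas flow past a body, for the
hard-sphere Boltzmann equation and the Navier--Stokes--Fourier system. Every
solution that tends to a moving subsonic state at infinity has an Oseen wake,
up to an error $O(|x|^{-\beta})$ in local mean square for each $\beta<1$. We
assume no rate of convergence, no bound on the entropy production, and no
smallness near the body. On the whole plane, a nonnegative solution that is
merely close to such a state outside a disc is constant. This Liouville theorem
fails at every sonic or supersonic state. The proofs rest on an interior
estimate that is uniform in the Knudsen number.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the behavior at infinity of steady plane flows of a gas,
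governed either by the hard-sphere Boltzmann equation
\begin{equation}\tag{B}\label{B}
\xi\cdot\nabla f=Q(f,f),\qquad x\in\R^2,\ \xi\in\R^3,
\end{equation}
or by the Navier--Stokes--Fourier system
\begin{equation}\tag{NSF}\label{NSF}
\dv\big(F(\mathsf V)-\cD[\mathsf V]\big)=0,\qquad
\mathsf V=(\rho,u,T)\in\R_+\times\R^3\times\R_+ .
\end{equation}
Throughout, $\partial_3=0$. In \eqref{B}, $Q$ is the symmetric bilinear form with
\[
Q(f,f)=\int_{\R^3}\int_{S^2}|\omega\cdot(\xi-\xi_*)|\,(f'f'_*-ff_*)\,d\omega\,d\xi_*
\]
in the usual notation \cite{Ce}. In \eqref{NSF}, $p=\rho T$,
$H=c_pT+|u|^2/2$ with $c_p>1$, and
\begin{gather*}
F_j=(\rho u_j,\ \rho u_ju+pe_j,\ \rho u_jH),\qquad
\cD_j=(0,\ \sigma e_j,\ u\cdot\sigma e_j+\kappa(T)\partial_jT),\\
\sigma=\mu(T)\big(\nabla u+\nabla u^{\mathrm T}-\tfrac23\dv u\,I\big)+\lambda(T)\dv u\,I,
\end{gather*}
with smooth coefficients $\mu,\kappa>0$ and $\lambda\ge0$.

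By a rotation, a choice of units and a Galilean shift along $e_3$, any constant
state takes the form $\bar V=(1,\bar u,1)$, $\bar u=ae_1$. We write
$\mu,\lambda,\kappa$ for the transport coefficients at $\bar V$. For \eqref{B}
these are the Chapman--Enskog coefficients, with $\lambda=0$ and $c_p=5/2$. The
speed of sound is $\sqrt\gamma$, where $\gamma=c_p/(c_p-1)$. Let
\[
M_V=\rho(2\pi T)^{-3/2}e^{-|\xi-u|^2/2T},\qquad \bar M=M_{\bar V},\qquad
\|h\|^2=\int\jb\xi\,|h|^2\bar M^{-1}d\xi,
\]
and let $\bH$ be the Hilbert space with this norm. A solution of \eqref{B} is a
distributional solution in $L^\infty_{\rm loc}(dx;\bH)$. A solution of
\eqref{NSF} is a $C^2$ solution. We use two hypotheses.

\smallskip
\noindent{\bf Hypothesis (H1)} The state $\bar V$ is moving and subsonic:
$0<a<\sqrt\gamma$.

\smallskip
\noindent{\bf Hypothesis (H2)} The flow, $f$ or $\mathsf V$, is a solution
outside some disc.

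\smallskip
Nothing is assumed about the body, the boundary condition, or the size of the
flow inside the disc. We measure the distance from $\bar V$ at infinity by
\[
\eps_\infty=\lim_{R\to\infty}\esssup_{|x|>R}\|f-\bar M\|,\qquad\text{respectively}\qquad
\eps_\infty=\limsup_{|x|\to\infty}|\mathsf V-\bar V|.
\]
The condition at infinity in the problem of flow past a body is $\eps_\infty=0$.

\subsection{The formal far field}
Let $\cJ=(\cJ_0,\dots,\cJ_4)$ be the outward flux of mass, momentum and energy
through a large circle. It does not depend on the circle. For an impermeable
body, $-\cJ_1$ is the drag and $-\cJ_2$ is the lift. Put
\begin{equation}\label{ell}
\ell_1=(-a,1,0,0,0),\quad \ell_2=c_p^{-1}\big(\tfrac{a^2}2-c_p,-a,0,0,1\big),\quad
\ell_3=(0,0,0,1,0),\qquad b_i=\ell_i\cdot\cJ .
\end{equation}
Let $\nu_1=\nu_3=\mu$ and $\nu_2=\kappa/c_p$. The fundamental solution of
$a\partial_1-\nu_i\Delta$ is
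\[
\Gamma_i(x)=\frac{e^{ax_1/2\nu_i}}{2\pi\nu_i}K_0\Big(\frac{a|x|}{2\nu_i}\Big)
\sim\frac{e^{-a(|x|-x_1)/2\nu_i}}{\sqrt{4\pi\nu_ia|x|}}\qquad(|x|\to\infty).
\]
Linearization about $\bar V$ predicts that the leading disturbance of
$(\rho,u,T)$ is the \emph{Oseen wake}
\[
V_{\rm w}=\big(-b_2\Gamma_2,\ (b_1\Gamma_1,0,b_3\Gamma_3),\ b_2\Gamma_2\big).
\]

Flows with this behavior are called \emph{physically reasonable}, after Finn
\cite{Fi}. The question is whether every solution is physically reasonable.
Smallness of the disturbance does not justify the linearization. At distance $R$
the wake has width $R^{1/2}$, so the linear theory needs a transverse velocity
$o(R^{-1/2})$, whereas $\eps_\infty=0$ gives only $o(1)$.

\subsection{Main results}
Our first result answers this question at all subsonic speeds.

\begin{theorem}\label{t:wake}
Assume (H1), (H2) and $\eps_\infty=0$. Then, for every $\beta<1$,
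\[
\big\|f-\bar M-dM_{\bar V}V_{\rm w}\big\|_{L^2(B_1(x);\bH)}=O(|x|^{-\beta}),
\quad\text{respectively}\quad
\big\|\mathsf V-\bar V-V_{\rm w}\big\|_{L^2(B_1(x))}=O(|x|^{-\beta}).
\]
\end{theorem}

The wake carries no flux of $\xi_2$-momentum, so for \eqref{B} an exponent
$\beta>1$ is impossible when $\cJ_2\ne0$. Next, the existence of a limit need not
be assumed. For $f\ge0$ define the entropy production
\[
\cP(f)=\frac14\iiint|\omega\cdot(\xi-\xi_*)|\,(f'f'_*-ff_*)\log\frac{f'f'_*}{ff_*}\,d\omega\,d\xi_*\,d\xi
\]
and, for a Maxwellian $M$, the relative entropy flux
$J(f|M)=\int(\xi_1,\xi_2)\big(f\log\frac fM-f+M\big)d\xi$.

\begin{theorem}\label{t:limit}
Assume (H1). There is $\eps_0>0$ with the following property. If (H2) holds and
$\eps_\infty<\eps_0$, then for some constant state $V_\infty$ the function
$\|f-M_{V_\infty}\|$, respectively $|\mathsf V-V_\infty|$, belongs to $L^{7/2}$
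near infinity. For \eqref{NSF}, $\nabla u$ and $\nabla T$ belong to $L^2$ near
infinity. For \eqref{B} with $f\ge0$ and almost every large $R$,
\begin{equation}\label{osw}
\int_{|x|>R}\cP(f)\,dx=\int_{|x|=R}J(f|M_{V_\infty})\cdot\frac x{|x|}<\infty .
\end{equation}
\end{theorem}

If $\cJ_0=\cJ_4=0$, expanding $J$ turns \eqref{osw} into Oswatitsch's relation
\cite{Os}: the power $-u_\infty\cdot(\cJ_1,\cJ_2,\cJ_3)$ of the drag is
$T_\infty$ times the sum of the entropy leaving the disc and the entropy produced
outside it. When there is no body we obtain a Liouville theorem.

\begin{theorem}\label{t:liouville}
Assume (H1). A nonnegative solution of \eqref{B} on $\R^2$ with
$\eps_\infty<\eps_0$ is a constant Maxwellian. A solution of \eqref{NSF} on
$\R^2$ with $\eps_\infty<\eps_0$ is constant.
\end{theorem}

The estimate behind these results has the following scaled form.

\begin{theorem}\label{t:uniform}
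Assume (H1) and let $2\le q<\infty$. There are $\eps,C>0$ such that, if
$0<\Kn\le1$ and $f$ solves $\xi\cdot\nabla f=\Kn^{-1}Q(f,f)$ in $B_4$ with
$\|f-\bar M\|\le\eps$, then some smooth $V=(\rho,u,T)$ satisfies
\[
\|f-M_V\|_{L^2(B_1;\bH)}\le C\sqrt{\Kn},\qquad
\big\|\,|\nabla p|+|\nabla(u_2/u_1)|+|u\cdot\nabla V|+\Kn|\nabla^2V|\,\big\|_{L^q(B_1)}\le C.
\]
\end{theorem}

\begin{remark}
The bound $a<\sqrt\gamma$ is sharp in Theorems \ref{t:limit}--\ref{t:uniform}. If
$a\ge\sqrt\gamma$, choose a unit vector $n\in\R^2$ with $an_1=\sqrt\gamma$. There
are standing shock profiles with normal $n$ arbitrarily close to $\bar V$; see
\cite{Gi} for \eqref{NSF} and \cite{CN,LY1,MZ} for \eqref{B}. They violate all
three conclusions.
\end{remark}

\subsection{Discussion and open problems}
For incompressible plane flow, Smith \cite{Sm} obtained the wake under the
assumption $u-u_\infty=O(|x|^{-\alpha})$, $\alpha>1/4$. Amick \cite{Am}, for
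symmetric flows, and Sazonov \cite{Sa} replaced this rate by finiteness of the
Dirichlet integral. Korobkov, Pileckas and Russo \cite{KPR} showed that such
solutions always have a limit. The three-dimensional wake theorem is due to
Babenko \cite{Ba}; see \cite{Ga} for the whole theory.

For a gas, the results known to us concern small solutions built by perturbation:
\cite{GNP,DN} for plane compressible flow, and \cite{UA,EGM} for the Boltzmann
equation in three dimensions. We know of no earlier description of the far field
of an arbitrary solution of \eqref{B} or \eqref{NSF}.

Bounded steady incompressible flows in the plane are constant \cite{KNSS}. The
proof uses the maximum principle for the vorticity, which a gas lacks. Liouville
theorems for barotropic flow \cite{Ch,LiY,CFY} instead assume global
integrability or decay. In the plane, for example, Li and Yu assume
$\rho\in L^\infty$, $\nabla u\in L^2$ and $u\in L^6$. Theorem \ref{t:liouville}
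treats a different regime, a moving gas, and requires no decay. For solutions of
\eqref{B} depending on one variable, rigidity near a noncharacteristic Maxwellian
follows from the center manifold theorems of \cite{LY2,PZ}.

Our proof has three steps. First, the high frequencies are controlled by the low
ones. As in Pogan and Zumbrun \cite{PZ}, we invert the steady kinetic operator as
a Fourier multiplier on an $L^2$ space with a decaying weight, and use the
supremum norm only to make the nonlinearity small. We combine this with the
decomposition about a local Maxwellian of \cite{LYY}. Second, the low frequencies
split into an elliptic pair and three convected quantities, and we straighten the
streamlines by the von Mises transformation. Both devices are familiar in inviscid
theory; see \cite{CCF}, and \cite{HN} for the flow angle in a Liouville problem.
Third, we estimate \emph{second} derivatives in $L^q$. At that level every
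nonlinear error is absorbed by interpolation against the supremum norm, and a
cutoff at scale $R$ costs $R^{2/q-1}$, which is small for $q>2$. We then lower
$q$ by a perturbation argument in the spirit of \cite{Ba,Ga}.

We do not address existence. The state at rest, the wake problem for
$a\ge\sqrt\gamma$, subsonic flows with large oscillation at infinity, and
three-dimensional flows also lie outside our method.

\medskip
\noindent{\bf Notation.} We write $\jb x=(1+|x|^2)^{1/2}$. The disc of radius $R$
about $x$ is $B_R(x)$, and $B_R=B_R(0)$. The centered maximal function over radii
at most $\varrho$ is $\cM_\varrho$, and $\cM=\cM_\infty$. The linearization of
$\cD[V]$ at $\bar V$ is $\bar\cD\nabla V$, and $\bar\sigma$ is its stress.

\section{Reduction to low frequencies}\label{s:red}

We assume (H1) from now on and work in one of two settings.
\begin{itemize}
\item[(E)] $\Omega=\{|x|>R_0\}$ with $R_0\ge3$, and the flow is a solution within
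$\eps$ of $\bar M$, or of $\bar V$, on $\{|x|>R_0-2\}$.
\item[(I)] $\Omega=B_{3R}$ with $R\ge1$, and $f$ solves \eqref{B} with
$\|f-\bar M\|\le\eps$ on $B_{4R}$.
\end{itemize}
Let $d(x)=\operatorname{dist}(x,\R^2\setminus\Omega)$. Take a smooth cutoff
$0\le\chi\le1$ with $|\nabla\chi|\le2$, equal to $1$ on $\Omega$ and supported at
distance less than $1$ from $\Omega$. Set $g=\chi(f-\bar M)$ or
$g=\chi(\mathsf V-\bar V)$. The total flux of the truncated flow is
\[
\cF_{*j}=\int\xi_j\Psi(\bar M+g)\,d\xi,\quad\Psi=(1,\xi,\tfrac12|\xi|^2),
\qquad\text{or}\qquad \cF_*=F(\bar V+g)-\cD[\bar V+g].
\]
Its divergence $S=\dv\cF_*$ is bounded, has compact support, and vanishes in
$\Omega$. In setting (E), $\int S=\cJ$.

Fix a radial Schwartz function $\phi$ with $\hat\phi=1$ near $\overline{B_1}$ and
$\operatorname{supp}\hat\phi\subset B_2$. For $0<\delta\le\frac12$ let
$\phi_\delta=\delta^2\phi(\delta\,\cdot)$, $\Pi h=\phi_\delta*h$ and
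$\cA_\delta h=\delta^2\jb{\delta\,\cdot}^{-4}*h$. Writing $|\cdot|$ for the norm
of the relevant Hilbert space, we define
\begin{gather}
G=\Pi g,\qquad r=g-G,\qquad X=|\nabla^2G|,\qquad E=|\nabla G|^2,\notag\\
Z=\cA_1(\eps X+E)+K_*\jb d^{-2},\qquad Y=\delta\cA_\delta X+KZ.\label{Y}
\end{gather}
The function $Y$ will bound all error terms. The number $K\ge1$ will depend only
on $\delta$. The number $K_*\ge1$ is chosen large enough to bound the sources
created by $\chi$, and is enlarged once in Lemma \ref{l:psi}. It may depend on the
solution in setting (E), but only on $\delta$ in setting (I).

Fix exponents $1<q_0\le2$ and $3\le q_1<\infty$. Constants $C,c$ depend only on
the equation, $a$, $q_0$ and $q_1$. Further dependence is shown by a subscript,
and $C_*$ may depend on $\delta$ and $K_*$. Parameters are chosen in the order
$q_0,q_1$, then $\delta$, then $K$, then $\eps$.

\subsection{Weighted estimates}
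For $0<\theta\le1$ let $[h]_x=\|\jb{\theta(\cdot-x)}^{-6}h\|_{L^2}$.

\begin{lemma}\label{l:w}
The following hold for functions with values in a Hilbert space.
\begin{enumerate}
\item[(i)] $|\nabla^jG|\le C\eps$ for $j\le3$,
$\ \eps X+E+\eps|\nabla^3G|\le CZ$, and $|\nabla^3G|\le C\delta\cA_\delta X$.
\item[(ii)] $Z(x+y)\le C\jb y^4Z(x)$ and $[Z]_x\le C_\theta Z(x)$.
\item[(iii)] Let $j\le2$. If $|h|\le Z$, then $|\nabla^j\Pi h|\le C_\delta Z$. If
$|\nabla^2h|\le Z$, then $|\nabla^j(1-\Pi)h|\le C_\delta Z$. For any $h$,
$|\nabla^j\Pi h(x)|\le C_\delta[h]_x$.
\item[(iv)] If an operator-valued symbol $\cR(k)$ is bounded together with all its
derivatives, then $[\cR(D)h]_x\le C_\cR[h]_x$, uniformly in $x$ and $\theta$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first bound in (i) is clear. For the others, differentiate the identities
$G=\phi*G=\phi_{2\delta}*G$, and use the Cauchy--Schwarz inequality for $E$.
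Assertion (ii) follows from $\jb{x+y}\le2\jb x\jb y$.

The first bound in (iii) follows from (ii). So does the second, by Taylor's
formula, since $\phi_\delta$ is radial with integral one. The third is the
Cauchy--Schwarz inequality.

By Plancherel's theorem, $\|\jb{\theta\,\cdot}^{6}h\|_{L^2}$ is equivalent to
$\sum_{|\alpha|\le6}\theta^{|\alpha|}\|\partial^\alpha\hat h\|_{L^2}$. The Leibniz
rule shows that $\cR(D)^*$ is bounded in this norm. Duality and translation give
(iv).
\end{proof}

The next proposition reduces both models to the same approximate fluid system. For
\eqref{NSF}, $r'$ denotes the velocity and temperature components of $r$.

\begin{proposition}\label{p:red}
For each $\delta$ there are $K$ and $\theta$ such that, for sufficiently small
$\eps$, there is a smooth $V=(\rho,u,T)$ on $\R^2$, with bounded derivatives and
$|V-\bar V|\le C\eps$, satisfying
\begin{gather}
|\nabla V|^2\le CE,\qquad|\nabla^2V|\le C(X+Y),\qquad X\le C(|\nabla^2V|+Y),\label{ra}\\
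\Pi\cF_*=F(V)-\bar\cD\nabla V-e,\qquad|e|\le C\big(X+Y+|V-\bar V|\sqrt E\big),\label{rb}\\
|\nabla e|+|\Pi S|+|\nabla\dv F(V)|\le CY,\qquad[r]_x\le Y(x).\label{rc}
\end{gather}
For \eqref{B}, $\bar M+G=M_V+N$ with $\|N\|\le C\min(\sqrt E+Y,\sqrt Y)$. For
\eqref{NSF}, $V=\bar V+G$ and $[\nabla r']_x\le Y(x)$.
\end{proposition}

\subsection{The Boltzmann equation}
Let $\bH'$ be the dual of $\bH$ for the pairing
$(h_1,h_2)=\int h_1\overline{h_2}\,\bar M^{-1}$, with norm $\|\cdot\|_*$.
Multiplication by $\xi_j$ is bounded from $\bH$ to $\bH'$. Let $P$ be the
projection onto the span of $\Psi\bar M$ that is orthogonal for this pairing. Put
$P^\perp=1-P$ and $L=-2Q(\bar M,\cdot)$. We use the following standard facts
\cite{Ce,GPS,MZ}. The operator $L$ is symmetric, $LP=0$, $PQ=0$, and
\begin{equation}\label{Q}
\|Q(h_1,h_2)\|_*\le C\|h_1\|\|h_2\|,\qquad (Lh,h)\ge c\|P^\perp h\|^2 .
\end{equation}
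Thus $L^{-1}P^\perp:\bH'\to\bH$ is bounded. The Chapman--Enskog formula, which
defines $\mu,\kappa>0$, is
\begin{equation}\label{CE}
\int\xi_j\Psi\,L^{-1}P^\perp\big(\xi\cdot dM_{\bar V}\nabla V\big)\,d\xi=\bar\cD_j\nabla V .
\end{equation}

\begin{lemma}\label{l:res}
For $k\in\R^2\setminus\{0\}$, the operator $\cL(k)=i\xi\cdot k+L:\bH\to\bH'$ is
invertible, and $\|\cL(k)^{-1}\|\le C(1+|k|^{-2})$.
\end{lemma}

\begin{proof}
Let $\cL(k)h=z$. The real part of $(z,h)$ gives
$c\|P^\perp h\|^2\le\|z\|_*\|h\|$. Now pair the equation with $(\xi\cdot n)Ph$,
where $n=k/|k|$. Since $P$ has finite rank,
$((\xi\cdot n)Ph,(\xi\cdot n)Ph)\ge c\|Ph\|^2$. Hence
\[
\|Ph\|\le C(1+|k|^{-1})\|P^\perp h\|+C|k|^{-1}\|z\|_* .
\]
Together these give $\|h\|\le C(1+|k|^{-2})\|z\|_*$. The adjoint $\cL(-k)$
satisfies the same bound, so $\cL(k)$ is onto.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:red}, case \eqref{B}]
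Take $\theta=1$. We have
\[
\xi\cdot\nabla g+Lg=Q(g,g)+\tilde S,\qquad
\tilde S=(\xi\cdot\nabla\chi)(f-\bar M)+(\chi-\chi^2)Q(f-\bar M,f-\bar M),
\]
with $\|\tilde S\|_*\le Z$. By Lemma \ref{l:res} and the formula
$\partial_{k_j}\cL^{-1}=-\cL^{-1}i\xi_j\cL^{-1}$, the symbols
$\cR=(1-\hat\phi(k/\delta))\cL(k)^{-1}$ and $\cR_1=-|k|^{-2}\cR$ are bounded with
all derivatives. In the sense of tempered distributions,
\[
r=\cR(D)\big(Q(g+G,r)+\tilde S\big)+\cR_1(D)\Delta Q(G,G).
\]
Since $\|\nabla^2Q(G,G)\|_*\le C(\eps X+E)\le CZ$, Lemma \ref{l:w} gives
$[r]_x\le C_\delta(\eps[r]_x+Z(x))$. The left side is finite because $r$ is
bounded. Thus $[r]_x\le C_\delta Z(x)$ for small $\eps$.

Applying $\Pi$ to the equation gives
\begin{equation}\label{Geq}
\xi\cdot\nabla G+LG=Q(G,G)+z,\qquad z=\Pi\big(Q(g+G,r)+\tilde S\big)-(1-\Pi)Q(G,G).
\end{equation}
By Lemma \ref{l:w}(iii) we can fix $K$ so that $[r]_x$, $\|\nabla^jz\|_*$ and
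$|\nabla^j\Pi S|$, $j\le2$, are at most $KZ\le Y$.

Let $V$ consist of the density, velocity and temperature of $\bar M+G$, and put
$N=\bar M+G-M_V$. Then $PN=0$. The field $V$ is a smooth function of $PG$, and
$V\mapsto M_V\in\bH$ is smooth near $\bar V$. This gives the first two bounds in
\eqref{ra}, and $|V-\bar V|+\|N\|\le C\eps$.

Differentiating \eqref{Geq} twice and applying $L^{-1}P^\perp$, we obtain
$\|P^\perp\nabla^2G\|\le C(\|\nabla^3G\|+Y)\le CY$. Since
$P^\perp dM_{\bar V}=0$, we also have
$\|P^\perp\nabla^2M_V\|\le C(\eps|\nabla^2V|+E)\le CY$. Therefore
$\|\nabla^2N\|\le CY$. This gives the last bound in \eqref{ra}. It also bounds
$\nabla\dv F(V)$, because $\Pi\cF_{*j}=F_j(V)+\int\xi_j\Psi N$.

Next, $Q(M_V,M_V)=0$, so \eqref{Geq} can be written as
\[
N=L^{-1}P^\perp(-\xi\cdot\nabla G+\mathcal Q+z),\qquad
\mathcal Q=Q\big(2(M_V-\bar M)+N,N\big).
\]
Since $\|\mathcal Q\|_*\le C\eps\|N\|$, we get $\|N\|\le C(\sqrt E+Y)$. As
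$\|N\|\le C\eps$, this implies $\|N\|\le C\sqrt Y$. Differentiating once and using
$\|\nabla\mathcal Q\|_*\le C\eps\|\nabla N\|+C\sqrt E\|N\|$, we find
\[
\|\nabla N\|\le C(X+Y),\qquad\|\nabla\mathcal Q\|_*\le CY,\qquad
\|\mathcal Q\|_*\le C\big(|V-\bar V|\sqrt E+Y\big).
\]
By \eqref{CE}, the identity in \eqref{rb} holds with
\[
e_j=\int\xi_j\Psi\,L^{-1}P^\perp\big(\xi\cdot\nabla N+\xi\cdot(dM_V-dM_{\bar V})\nabla V-\mathcal Q-z\big)\,d\xi .
\]
The bounds on $e$ and $\nabla e$ follow term by term.
\end{proof}

\subsection{The Navier--Stokes--Fourier system}
The continuity equation is quasilinear, so we use the relative entropy method
\cite{Da} in place of Lemma \ref{l:res}. Let
\[
s=c_p\log T-\log p,\qquad
\Xi=\Big(c_p-s-\frac{|u|^2}{2T},\ \frac uT,\ -\frac1T\Big),\qquad
\mathsf q_j=-\rho u_js .
\]
Then $\Xi$ is a coordinate system near $\bar V$, and
$\Xi\cdot dF_j=d\mathsf q_j$. Hence $\partial F_j/\partial\Xi$ is symmetric. For
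two fields $V_*$ and $V$, with a star denoting evaluation at $V_*$, put
\[
J(V_*|V)=\mathsf q_*-\mathsf q-\Xi\cdot(F_*-F)-(\Xi_*-\Xi)\cdot(\cD_*-\cD),\qquad
h=\dv(F_*-\cD_*-F+\cD).
\]
Differentiating and using the symmetry gives
\begin{equation}\label{rel}
\dv J(V_*|V)+\nabla(\Xi_*-\Xi):(\cD_*-\cD)=(\Xi_*-\Xi)\cdot h+O\big(|\nabla V||V_*-V|^2\big).
\end{equation}

\begin{proof}[Proof of Proposition \ref{p:red}, case \eqref{NSF}]
Take $V_*=\bar V+g$ and $V=\bar V+G$, and let $\varsigma=|r|+|\nabla r'|$. The
second term in \eqref{rel} equals
\[
\mu|\nabla r_u|^2+(\lambda+\tfrac\mu3)(\dv r_u)^2+\kappa|\nabla r_T|^2
+\mu\dv(r_u\cdot\nabla r_u-r_u\dv r_u)+O(\eps\varsigma^2).
\]
Consequently
\begin{equation}\label{cacc}
\dv J'+c|\nabla r'|^2\le C\eps\varsigma^2+C|r||h|,\qquad|J'|\le C|r|\varsigma .
\end{equation}
The same inequality holds with $V,r,h$ replaced by $\bar V,g,S$. Testing that
version against squares of unit-scale cutoffs shows that the velocity and
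temperature gradients of $V_*$ are uniformly locally in $L^2$. Thus
$[\varsigma]_x<\infty$, and we may test \eqref{cacc} against
$\jb{\theta(\cdot-x)}^{-12}$:
\begin{equation}\label{n1}
[\nabla r']_x^2\le C(\eps+\theta)[\varsigma]_x^2+C[\varsigma]_x[h]_x .
\end{equation}

The Fourier transform of $r$ vanishes on $B_\delta$. Lemma \ref{l:w}(iv), applied
to $(1-\hat\phi(2k/\delta))k_i/|k|^2$, gives $[r']_x\le C_\delta[\nabla r']_x$.
The linearization of $\rho u_j(u-\bar u)+pe_j$ is
$\bar u_jr_u+(r_\rho+r_T)e_j$. So the mass and momentum components of $h$ satisfy
\[
\partial_ir_\rho=h_i-\bar u_ih_0+\dv\mathsf T_i\quad(i=1,2),\qquad
|\mathsf T|\le C(|r'|+|\nabla r'|+\eps|r|).
\]
The same lemma gives $[r_\rho]_x\le C_\delta([\mathsf T]_x+[h]_x)$. Hence
$[\varsigma]_x\le C_\delta([\nabla r']_x+[h]_x)$ for small $\eps$, with $C_\delta$
independent of $\theta$. Fixing $\theta=\theta(\delta)$ small in \eqref{n1}, we
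conclude that $[\varsigma]_x\le C_\delta[h]_x$.

To estimate $h$, let $\cN[g]$ be $\cF_*$ minus its constant and linear parts in
$g$. Since $\cD$ is linear in $\nabla u$ and $\nabla T$, we have
$|\cN[g]-\cN[G]|\le C\eps\varsigma$. By Lemma \ref{l:w}(i),
$|\nabla^2\cN[G]|\le CZ$. Now
\[
z:=\Pi\cF_*-F(V)+\cD[V]=\Pi(\cN[g]-\cN[G])-(1-\Pi)\cN[G],\qquad h=(1-\Pi)S+\dv z .
\]
Thus $[h]_x\le C_\delta(\eps[\varsigma]_x+Z(x))$. For small $\eps$ we obtain
$[\varsigma]_x\le C_\delta Z(x)$, and then
$|\nabla^jz|+|\nabla^j\Pi S|\le C_\delta Z$ for $j\le2$. Fix $K$ larger than these
constants and put $e=\cD[V]-\bar\cD\nabla V-z$. Since $|\nabla^2\cD[V]|\le CY$ by
Lemma \ref{l:w}(i), all the assertions follow.
\end{proof}

\section{Elliptic and convected variables}\label{s:split}

Until Section \ref{s:ent}, $V$ is the field of Proposition \ref{p:red}, and all
fluid quantities are computed from it. Let $m=\rho(u_1,u_2)$ and
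$s=c_p\log T-\log p$. Define
\[
\zeta=(p,\vartheta),\quad\vartheta=\frac{u_2}{u_1},\qquad
W=\Big(\frac{H-s}a,\ \frac s{c_p},\ u_3\Big),\qquad
\Lambda=X+Y+|\nabla\zeta| .
\]
At $\bar V$ we have
\begin{equation}\label{dW}
dW_1=du_1+dp/a,\qquad dW_2=dT-dp/c_p,\qquad dW_3=du_3 ,
\end{equation}
so $(W,\zeta)$ are coordinates near $\bar V$. By \eqref{ra},
\begin{equation}\label{XW}
X\le C(|\nabla^2W|+|\nabla^2\zeta|+Y),\qquad|\nabla^2W|+|\nabla^2\zeta|\le C(X+Y).
\end{equation}
Introduce the constant-coefficient operator
\[
\cC\zeta=\big(a^2\partial_2\vartheta-(1-a^2/\gamma)\partial_1p,\ \ a^2\partial_1\vartheta+\partial_2p\big).
\]
The determinant of its symbol is a nonzero multiple of
$(1-a^2/\gamma)k_1^2+k_2^2$. So $\cC$ is elliptic by (H1).

\begin{lemma}\label{l:split}
At every point of $\R^2$,
\begin{gather}
|\cC\zeta|\le C(\eps|\nabla\zeta|+X+Y),\qquad|\cC\nabla\zeta|\le CY,\label{s1}\\
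|m\cdot\nabla W_i-\nu_i\Delta W_i|\le C(|\nabla^2\zeta|+Y),\label{s2}\\
|u\cdot\nabla V|+|\dv u|\le C\Lambda.\label{s3}
\end{gather}
\end{lemma}

\begin{proof}
Write $\dv F(V)=(\mathsf f_0,\dots,\mathsf f_4)$. Then $\dv m=\mathsf f_0$ and
\begin{equation}\label{id}
\begin{gathered}
m\cdot\nabla u_i+\partial_ip=\mathsf f_i-u_i\mathsf f_0,\qquad
m\cdot\nabla H=\mathsf f_4-H\mathsf f_0,\\
T\,m\cdot\nabla s=m\cdot\nabla H-\textstyle\sum_iu_i(m\cdot\nabla u_i+\partial_ip).
\end{gathered}
\end{equation}
Write $A\equiv A'$ if $A-A'$ is a linear combination of the $\mathsf f_j$ with
coefficients smooth in $V$. By Proposition \ref{p:red} and
$|\mathsf f_j|\le C\sqrt E$, this implies
\[
|A-A'|\le C(X+Y),\qquad|\nabla(A-A')|\le CY .
\]
Since $\log\rho=\gamma^{-1}\log p-s/c_p$, we have
$\dv u\equiv-u\cdot\nabla p/(\gamma p)$. Also $m\cdot\nabla W\equiv0$. This proves
\eqref{s3}, and shows that $|\nabla\dv u|\le C(|\nabla^2\zeta|+Y)$.

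The identities $u_1^2\partial_2\vartheta=u_1\dv u-u\cdot\nabla u_1$ and
$u_1u\cdot\nabla\vartheta=u\cdot\nabla u_2-\vartheta\,u\cdot\nabla u_1$ give
\begin{equation}\label{CR}
\rho u_1^2\partial_2\vartheta-\partial_1p+\frac{\rho u_1}{\gamma p}u\cdot\nabla p\equiv0,\qquad
\rho u_1u\cdot\nabla\vartheta+\partial_2p-\vartheta\partial_1p\equiv0 .
\end{equation}
The left sides form a first-order system in $\zeta$ alone. Its coefficients are
smooth in $V$ and equal those of $\cC$ at $\bar V$. Both bounds in \eqref{s1}
follow.

Finally, $\dv F(V)=\dv\bar\cD\nabla V+O(Y)$. Inserting this in \eqref{id} gives,
up to errors $O(Y)$,
\[
m\cdot\nabla W_1=\mu\Delta u_1+(\lambda+\tfrac\mu3)\partial_1\dv u,\qquad
m\cdot\nabla W_2=\frac\kappa{c_p}\Delta T,\qquad m\cdot\nabla W_3=\mu\Delta u_3 .
\]
Together with \eqref{dW} and the bound on $\nabla\dv u$, this is \eqref{s2}.
\end{proof}

The drift $m$ in \eqref{s2} cannot be replaced by $ae_1$, since
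$\eps|\nabla W|$ is not controlled by second derivatives. We remove the difference
by a change of variables. Let $\nabla^\perp=(\partial_2,-\partial_1)$.

\begin{lemma}\label{l:psi}
If $K_*$ is large enough, there is a smooth $\psi$ on $\R^2$ with
\[
|\nabla\psi-ae_2|\le C\eps,\qquad|\nabla^\perp\psi-m|+|\nabla^2\psi|\le C\sqrt Y .
\]
\end{lemma}

\begin{proof}
The mass component $m_*$ of $\cF_*$ satisfies $|m_*-ae_1|\le C\eps$ and is
divergence free in $\Omega$. By \eqref{rb}, $m-\Pi m_*$ is the mass component of
$e$. It is $O(\eps)$ together with its gradient. Since $X^2\le C\eps X\le CY$, the
bounds \eqref{ra}--\eqref{rc} give $|\Pi m_*-m|+|\nabla\Pi m_*|\le C\sqrt Y$.

Let $m_0=0$ in setting (I) and $m_0=\cJ_0x/(2\pi|x|^2)$ in setting (E). In the
latter case $|\cJ_0|\le C\eps R_0$. The field $m_*-ae_1-m_0$ is $O(\eps)$ in
$\Omega$, is divergence free, and has no flux through circles. It therefore equals
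$\nabla^\perp\psi_0$ in $\Omega$, where $\psi_0$ has Lipschitz constant $C\eps$.
Extend $\psi_0$ to $\R^2$ with the same constant and put $\psi=ax_2+\Pi\psi_0$.
Then
\[
\nabla^\perp\psi-\Pi m_*=\Pi(\nabla^\perp\psi_0+ae_1-m_*).
\]
The field in parentheses is at most $C\jb d^{-1}$ in setting (I), and at most
$CR_0\jb d^{-1}$ in setting (E). So the left side and its gradient are at most
$\sqrt{K_*}\jb d^{-1}\le\sqrt Y$ for large $K_*$.
\end{proof}

Since $a>0$, the von Mises map $\Phi(x)=(x_1,\psi(x)/a)$ is a diffeomorphism of
$\R^2$ with $|D\Phi-I|\le C\eps$. If $h=\tilde h\circ\Phi$, then
$\nabla^\perp\psi\cdot\nabla h=\partial_2\psi\,(\partial_1\tilde h)\circ\Phi$.
Lemma \ref{l:psi} and the chain rule give
\begin{equation}\label{vm}
|a(\partial_1\tilde h)\circ\Phi-m\cdot\nabla h|+|(\nabla^2\tilde h)\circ\Phi-\nabla^2h|
\le C\eps\big(|m\cdot\nabla h|+|\nabla^2h|\big)+C\sqrt Y|\nabla h| .
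\end{equation}

For $q\in[q_0,q_1]$ and $1\le t\le\infty$ define
\[
\|h\|_{q,t}=\inf\{\|h_0\|_{L^q}+t\|h_1\|_{L^3}:\ h=h_0+h_1\},
\]
with $t=\infty$ giving the $L^q$ norm. These norms are monotone in $|h|$. A linear
operator that is bounded on $L^q$ and $L^3$ is bounded in them, uniformly in $t$.
The same is true of $\cM$. If $\|h\|_{q,t}$ stays bounded as $t\to\infty$, then
$h\in L^q$ by Fatou's lemma.

\begin{lemma}\label{l:lin}
Let $h\in C^2(\R^2)$, and let $\eps$ be small.
\begin{enumerate}
\item[(i)] If $h$ takes values in $\R^2$ and $\nabla h\in L^3$, then
$\|\nabla h\|_{q,t}\le C\|\cC h\|_{q,t}$.
\item[(ii)] If $h$ is scalar and
$|\nabla^2h|+|m\cdot\nabla h|+\sqrt Y|\nabla h|\in L^3$, then
\[
\|\nabla^2h\|_{q,t}\le C\|m\cdot\nabla h-\nu_i\Delta h\|_{q,t}+C\|\sqrt Y\,\nabla h\|_{q,t}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathcal O=a\partial_1-\nu_i\Delta$. The symbols
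$\mathfrak m=-k_jk_l/(iak_1+\nu_i|k|^2)$ satisfy
$|k^\alpha\partial^\alpha\mathfrak m|\le C$ for $\alpha\in\{0,1\}^2$. By the
Marcinkiewicz theorem \cite[Ch.~IV]{St1}, they are multipliers on every $L^q$,
$1<q<\infty$.

In case (ii), the function
$\partial_j\partial_l\tilde h-\mathfrak m(D)\mathcal O\tilde h$ lies in $L^3$ and
is annihilated by $\mathcal O$. The symbol of $\mathcal O$ vanishes only at $k=0$,
so this function is a polynomial, and hence zero. Thus
$\|\nabla^2\tilde h\|_{q,t}\le C\|\mathcal O\tilde h\|_{q,t}$. Now compose with
$\Phi$ and use \eqref{vm}. The terms of order $\eps$ are absorbed, because
$|m\cdot\nabla h|\le|m\cdot\nabla h-\nu_i\Delta h|+C|\nabla^2h|$.

For (i), argue in the same way with the Calder\'on--Zygmund operator
$\nabla\cC^{-1}$, without changing variables.
\end{proof}

\section{Estimates at large scales}

\subsection{The interior estimate}
We first show that $Y$ is small compared with $X$. The second bound below is a
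local form of a pointwise interpolation inequality; see \cite{MS}.

\begin{lemma}\label{l:max}
For $0<\varrho\le\infty$, $0<\delta\le1$ and $0\le h\le1$,
\[
\cA_\delta h\le C\cM_\varrho h+C_\delta\varrho^{-2},\qquad
E\le C\eps\cM_\varrho X+C\varrho^{-2}.
\]
\end{lemma}

\begin{proof}
The kernel of $\cA_\delta$ is radially decreasing with integral $C$, and its mass
outside $B_\varrho$ is at most $C_\delta\varrho^{-2}$. This gives the first bound.

By the divergence theorem, the mean of $\nabla G$ over $B_t(x)$ is at most
$Ct^{-1}\sup_{B_t(x)}|G|$. It differs from $\nabla G(x)$ by at most
$C\int_{B_t(x)}X(y)|x-y|^{-1}dy$. Hence
\begin{equation}\label{landau}
\sqrt{E(x)}\le Ct^{-1}\sup_{B_t(x)}|G|+Ct\,\cM_tX(x).
\end{equation}
Use $|G|\le C\eps$ and minimize over $t\le\varrho$.
\end{proof}

\begin{proposition}\label{p:int}
Let $\delta$, and then $\eps$, be sufficiently small. Suppose that $R\ge1$ and
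$d\ge R$ on $B_{2R}(x_0)$. Then, for $q\in[q_0,q_1]$,
\[
\|\Lambda\|_{L^q(B_R(x_0))}\le C_*\mathfrak b,\qquad
\mathfrak b:=R^{-1}\|V-\bar V\|_{L^q(B_{2R}(x_0))}+R^{2/q-2}.
\]
\end{proposition}

\begin{proof}
Let $\tau=(1-|x-x_0|^2/4R^2)_+$ and $w=\tau^4$. Then $|\nabla w|\le C\tau^3/R$ and
$|\nabla^2w|\le C/R^2$. In particular,
\begin{equation}\label{comm}
|\nabla w|\sqrt Y\le C(wY+R^{-2}).
\end{equation}
Apply Lemma \ref{l:lin}(i) to $w\partial_j\zeta$, and Lemma \ref{l:lin}(ii) to
$w(W_i-W_i(\bar V))$. Since $|\nabla V|\le C\sqrt Y$, \eqref{comm} shows that every
term containing a derivative of $w$ is at most
$C(wY+R^{-1}|V-\bar V|+R^{-2})$. By \eqref{s1} and \eqref{s2},
\[
\|w\nabla^2\zeta\|_{L^q}\le C\|wY\|_{L^q}+C\mathfrak b,\qquad
\|w\nabla^2W\|_{L^q}\le C\|w\nabla^2\zeta\|_{L^q}+C\|wY\|_{L^q}+C\mathfrak b .
\]
With \eqref{XW} this gives
\begin{equation}\label{XY}
\|wX\|_{L^q}\le C\|wY\|_{L^q}+C\mathfrak b .
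\end{equation}

For $x\in B_{2R}(x_0)$ use Lemma \ref{l:max} with $\varrho=R\tau(x)/4$. Since
$|\nabla\tau|\le1/R$, the weight $w$ is comparable to $w(x)$ on $B_\varrho(x)$.
Moreover $w(x)\varrho^{-2}\le CR^{-2}$. So on $B_{2R}(x_0)$, for $h=X$ or $h=E$,
\[
w\cA_\delta h+w\cA_1h\le C\cM(wh)+C_\delta R^{-2},\qquad wE\le C\eps\cM(wX)+CR^{-2}.
\]
The maximal theorem and \eqref{Y} give
\begin{equation}\label{YX}
\|wY\|_{L^q}\le C(\delta+K\eps)\|wX\|_{L^q}+C_*R^{2/q-2}.
\end{equation}
The constants $C$ in \eqref{XY} and \eqref{YX} do not depend on $\delta$. Choosing
$\delta$ small, and then $K\eps$ small, we obtain
$\|w(X+Y)\|_{L^q}\le C_*\mathfrak b$.

Finally apply Lemma \ref{l:lin}(i) to $w(\zeta-\zeta(\bar V))$. By \eqref{s1},
$\|w\nabla\zeta\|_{L^q}\le C\eps\|w\nabla\zeta\|_{L^q}+C_*\mathfrak b$, and the
first term is absorbed.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:uniform}]
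Dilating by $R=1/\Kn$ puts us in setting (I), where $C_*$ does not depend on $f$
or $R$. Take $q_0=2$ and $q_1=\max(q,3)$. Proposition \ref{p:int} gives
$\|\Lambda\|_{L^q(B_R)}\le C_*R^{2/q-1}$. By \eqref{ra} and \eqref{s3}, this is the
second estimate after rescaling. On $B_R$ we have $f-M_V=N+r$, and
\[
\int_{B_R}\big(\|N\|^2+\|r\|^2\big)\le C\int_{B_R}\big(Y+[r]_x^2\big)dx\le C\int_{B_R}(Y+Y^2)\le C_*R .
\]
This is the first estimate.
\end{proof}

\subsection{Integrability in an exterior domain}

\begin{proposition}\label{p:glob}
In setting (E), let $\delta$, and then $\eps$, be sufficiently small. Suppose that
$q_*<\infty$ and $1/q_0>2/3+1/q_*$. Then $\Lambda\in L^{q_0}\cap L^\infty$, and
there is a constant state $V_\infty$ with
\[
V-V_\infty\in L^{q_*},\qquad\zeta-\zeta(V_\infty)\in L^{2q_0/(2-q_0)} .
\]
\end{proposition}

\begin{proof}
For $R\ge R_0$, cover $\{4R\le|x|\le8R\}$ by a bounded number of discs of radius
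$R$ centered in it. Proposition \ref{p:int} bounds the $L^3$ norm of $\Lambda$ on
this annulus by $C_*R^{-1/3}$. Since $\Lambda$ is bounded, summing over dyadic $R$
gives $\Lambda\in L^3(\R^2)$.

We may therefore apply Lemma \ref{l:lin} to $\zeta$, $\partial_j\zeta$ and $W_i$
without a cutoff. With Lemma \ref{l:split} and \eqref{XW} this gives
\[
\|X\|_{q_0,t}\le C\|Y\|_{q_0,t},\qquad\|\nabla\zeta\|_{q_0,t}\le C\|X+Y\|_{q_0,t}
\qquad(t<\infty).
\]
Since $\jb d^{-2}\in L^{q_0}$, Lemma \ref{l:max} with $\varrho=\infty$ gives
\[
\|Y\|_{q_0,t}\le C(\delta+K\eps)\|X\|_{q_0,t}+C_* .
\]
All these norms are finite for $t<\infty$. Hence $\|\Lambda\|_{q_0,t}\le C_*$
uniformly in $t$, and $\Lambda\in L^{q_0}$.

By the Sobolev inequality, $\zeta$ differs from a constant by a function in
$L^{2q_0/(2-q_0)}\cap L^\infty\subset L^{q_*}$. By \eqref{vm} and \eqref{s3}, the
function $h_i=(a\partial_1-\nu_i\Delta)\tilde W_i$ lies in $L^{q_0}$. Since
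$\Gamma_i\in L^b$ for $3<b<\infty$, Young's inequality gives
$\Gamma_i*h_i\in L^{q_*}$. The difference $\tilde W_i-\Gamma_i*h_i$ solves the
homogeneous equation, so it is a polynomial. It lies in $L^\infty+L^{q_*}$, so it
is constant. The constants found for $W$ and $\zeta$ lie within $C\eps$ of their
values at $\bar V$, and they define $V_\infty$.
\end{proof}

\section{The wake}

Assume (H2) and $\eps_\infty=0$. Take $q_*>3$ close to $3$, then $q_0$ close to $1$
and $q_1$ large. Whatever $\eps$ these choices require, setting (E) holds for large
$R_0$. Since $G\to0$ at infinity, $V_\infty=\bar V$.

Write $V'=V-\bar V$, and define $W'$ and $\zeta'$ in the same way. In this section
$C$ may depend on the solution and on all parameters. The letter $\eta$ denotes
positive numbers, changing from line to line, that become arbitrarily small as
$q_*\to3$, $q_0\to1$ and $q_1\to\infty$.

\begin{lemma}\label{l:pt}
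We have
\[
|V'|\le C\jb x^{-1/2+\eta},\qquad\Lambda\le C\jb x^{-3/2+\eta},\qquad
\sqrt E+|\zeta'|\le C\jb x^{-1+\eta}.
\]
\end{lemma}

\begin{proof}
Let $|x_0|=4R$ be large. Propositions \ref{p:int} and \ref{p:glob} give
$\|V'\|_{L^{q_*}}+R\|\Lambda\|_{L^{q_*}(B_R(x_0))}\le C$. By Morrey's inequality,
$|\zeta'(x_0)|\le CR^{-2/q_*}$.

The rectangle $\Sigma$ centered at $\Phi(x_0)$, with horizontal side $R/4$ and
vertical side $R^{1/2}$, lies in $\Phi(B_R(x_0))$. The parabolic embedding
$W^{2,1}_q\subset L^\infty$ holds in one space dimension for $q>3/2$
\cite[Ch.~II, Lemma 3.3]{LSU}. After scaling it reads
\[
\sup_\Sigma|h|\le CR^{-3/(2q)}\big\|\,|h|+R|\partial_1h|+R|\partial_2^2h|\,\big\|_{L^q(\Sigma)} .
\]
Take $h=W'\circ\Phi^{-1}$ and $q=q_*$. By \eqref{vm},
$|W'(x_0)|\le CR^{-3/(2q_*)}$. This proves the first bound.

Proposition \ref{p:int} now gives
$\|\Lambda\|_{L^{q_1}(B_R(x_0))}\le CR^{-3/2+\eta}$. A bounded Lipschitz function
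$h$ satisfies
\begin{equation}\label{lip}
|h(x)|\le C\|h\|_{L^{q_1}(B_1(x))}^{q_1/(q_1+2)} ,
\end{equation}
so the second bound follows. Since $|G|\le C(|V'|+\sqrt Y)$, the bound on $\sqrt E$
follows from \eqref{landau} with $t=|x|^{1/2}$.

It remains to improve the bound on $\zeta'$. Let $\zeta_L=d\zeta_{\bar V}V'$, so
that $\zeta'-\zeta_L=O(|V'|^2)$. The relations \eqref{CR} are algebraic identities
in $(V,\nabla V)$. Evaluating their coefficients at $\bar V$ gives
$\cC\zeta_L=A\dv(dF_{\bar V}V')$ with a constant matrix $A$. By \eqref{rb},
\[
\cC\zeta_L=A\Pi S+\dv\mathsf T,\qquad
|\mathsf T|\le C\big(|V'|^2+\sqrt E+\Lambda\big)\le C\jb x^{-1+\eta}.
\]
Since a polynomial in $L^{q_1}$ vanishes,
$\zeta_L=\cC^{-1}A\Pi S+\cC^{-1}\dv\mathsf T$. The first term is $O(\jb x^{-1})$,
because $\Pi S$ is a Schwartz function. The operator $\cC^{-1}\dv$ is of
Calder\'on--Zygmund type. It is therefore bounded in the norm
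$\|\,|x|^\alpha\cdot\|_{L^{q_1}}$ for $0\le\alpha<2-2/q_1$ \cite{St2}. Hence
$\jb x^{1-\eta}\zeta_L\in L^{q_1}$, and \eqref{lip} completes the proof.
\end{proof}

For a small $c>0$ let $\varpi(x)=e^{-c(|x|-x_1)}$ and $\mathsf k=|x|^{-1}\varpi$.
The standard bounds on $K_0$ and $K_0'$ give
$\Gamma_i\le C|x|^{-1/2}\varpi$ and $|\nabla\Gamma_i|\le C\mathsf k$.

\begin{lemma}\label{l:conv}
As $|x|\to\infty$ the following hold.
\begin{enumerate}
\item[(i)] If $0\le h\le C\jb x^{-3/2+\eta}$ and $\int_{B_R}h\le CR^\eta$ for
$R\ge1$, then $\mathsf k*h=O(|x|^{-1+\eta})$.
\item[(ii)] If $0<\alpha<1$, then
$\mathsf k*\jb\cdot^{-1-\alpha}=O(|x|^{-(1+\alpha)/2})$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $|x|-x_1\ge x_2^2/(2|x|)$, we have
\[
\int_{B_\varrho}\mathsf k\le C\varrho^{1/2},\qquad
\int_{B_\varrho(x)}\mathsf k\le C|x|^{-1}\varrho\min(\varrho,|x|^{1/2})\quad
\text{if }\varrho\le|x|/2 .
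\]
Split the integration variable $y$ into dyadic annuli. By the first bound, the
region $|y|>|x|/2$ contributes $O(|x|^{-1+\eta})$ in (i) and
$O(|x|^{-1/2-\alpha})$ in (ii). In the region $|y|\le|x|/2$ we have
$\mathsf k(x-y)\le2/|x|$, which gives (i). For (ii), the second bound gives
\[
C|x|^{-1}\sum_{\varrho=2^j\ge1}\varrho^{-\alpha}\min(\varrho,|x|^{1/2})\le C|x|^{-(1+\alpha)/2}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:wake}]
Let $U_i=a^{-1}\ell_i\cdot(F_1(V)-F_1(\bar V))$. With $\bar H=c_p+a^2/2$,
\eqref{ell} gives
\[
\ell_1\cdot F_j=m_j(u_1-a)+p\delta_{1j},\qquad
c_p\ell_2\cdot F_j=m_j(H-\bar H)-a\ell_1\cdot F_j,\qquad\ell_3\cdot F_j=m_ju_3 .
\]
It follows that $dU=dW$ at $\bar V$, and that
$\ell_i\cdot F_2=O(|\zeta'||V'|)$. The quantities $\ell_i\cdot\bar\cD_j\nabla V$,
$i=1,2,3$, are $\bar\sigma_{1j}$, $\nu_2\partial_jT$ and $\mu\partial_ju_3$. Here
$\bar\sigma_{1j}-\mu\partial_ju_1=O(|\dv u|+|\nabla u_2|)$. By \eqref{dW} and
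\eqref{s3}, these quantities equal $\nu_i\partial_jU_i+O(\Lambda+|V'|\sqrt E)$.
Taking the divergence of \eqref{rb} and using Lemma \ref{l:pt}, we obtain
\[
(a\partial_1-\nu_i\Delta)U_i=\ell_i\cdot\Pi S+\dv\mathsf r_i,\qquad
|\mathsf r_i|\le C\big(\Lambda+\jb x^{-1+\eta}|U|+\jb x^{-2+\eta}\big).
\]
Thus $U_i=\Gamma_i*(\ell_i\cdot\Pi S)+\nabla\Gamma_i*\mathsf r_i$, because the
difference is a polynomial that tends to zero. The function $\ell_i\cdot\Pi S$ is
Schwartz with integral $b_i$. So the first term is $b_i\Gamma_i+O(|x|^{-1})$.

Suppose that, for some $\alpha\in[\frac12,1)$,
\begin{equation}\label{boot}
|U|\le C\big(\jb x^{-1/2}\varpi+\jb x^{-\alpha+\eta}\big).
\end{equation}
Then
$|\mathsf r_i|\le C(\Lambda+\jb x^{-3/2+\eta}\varpi+\jb x^{-1-\alpha+\eta})$. The
first two terms satisfy the hypotheses of Lemma \ref{l:conv}(i); for $\Lambda$ this
follows from $\Lambda\in L^{q_0}$ and H\"older's inequality. Lemma
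\ref{l:conv}(ii) applies to the third. Hence
\[
U_i=b_i\Gamma_i+O\big(|x|^{-(1+\alpha)/2+\eta}\big),
\]
and \eqref{boot} holds with $(1+\alpha)/2$ in place of $\alpha$. By Lemma
\ref{l:pt} we may start from $\alpha=\frac12$. Given $\beta<1$, fix a number of
steps after which $\alpha>\beta$, and then choose the exponents so that the
accumulated $\eta$ is small. We obtain $U_i=b_i\Gamma_i+O(|x|^{-\beta})$.

Since $W'-U$ and $\zeta'$ are $O(|x|^{-1+\eta})$, \eqref{dW} gives
$V'=V_{\rm w}+O(|x|^{-\beta})$. In $\Omega$ we have $f=M_V+N+r$, or
$\mathsf V=V+r$. The bounds $\|N\|\le C(\sqrt E+Y)$ and
$\|r\|_{L^2(B_1(x))}\le CY(x)$, together with Lemma \ref{l:pt}, finish the proof.
\end{proof}

\section{Entropy production and the Liouville theorem}\label{s:ent}

Take $q_0=1.04$, $q_1=3$ and $q_*=7/2$. Let $\eps_0$ be a small value of $\eps$ for
which Proposition \ref{p:glob} holds.

\begin{proof}[Proof of Theorem \ref{t:limit}]
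Setting (E) holds for large $R_0$. Thus $V-V_\infty\in L^{7/2}$, and
$Y\in L^{q_0}\cap L^\infty$. In particular $\sqrt Y\in L^{7/2}$ and $Y\in L^2$.
Integrating the inequality $[r]_x^2\le Y(x)^2$ gives $r\in L^2$, and $r$ is
bounded. This proves the $L^{7/2}$ assertion.

Let $f\ge0$ solve \eqref{B}, and put $M_\infty=M_{V_\infty}$ and
$J=J(f|M_\infty)$. By Lemma \ref{l:H}, $\dv J=-\cP(f)$. Since
$z\log z-z+1\le C|z-1|^{7/4}$ for $z\ge0$, H\"older's inequality gives
\[
|J|\le C\|f-M_\infty\|^{7/4}\Big(\int\jb\xi\bar M^7M_\infty^{-6}d\xi\Big)^{1/8}.
\]
The integral is finite because $T_\infty$ is close to $1$. So $J\in L^2$ near
infinity, and the Cauchy--Schwarz inequality gives
\begin{equation}\label{flux0}
\lim_{R\to\infty}\frac1R\int_{R<|x|<2R}|J|\,dx=0 .
\end{equation}
Testing $\dv J=-\cP(f)$ against radial cutoffs now gives \eqref{osw}.

For \eqref{NSF}, let $(\rho,u,T)$ denote the components of $\mathsf V$, and put
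$J=J(\mathsf V|V_\infty)$. Then \eqref{rel} has no error term and reads
\begin{equation}\label{nsfent}
\dv J=-\cP,\qquad\cP=\frac{\sigma:\nabla u}T+\frac{\kappa(T)|\nabla T|^2}{T^2}\ge0 .
\end{equation}
Near infinity,
$|J|\le C|\mathsf V-V_\infty|\,(|\mathsf V-V_\infty|+\sqrt Y+|\nabla r'|)$. We have
$\nabla r'\in L^2$ by Proposition \ref{p:red}. So $J\in L^2$ near infinity,
\eqref{flux0} holds, and $\cP$ is integrable there. Hence $\nabla T$ and the
trace-free part of $\nabla u+\nabla u^{\mathrm T}$ are in $L^2$ near infinity. The
$(3,3)$ entry of that part is $-\frac23\dv u$, so the whole symmetric gradient is in
$L^2$.

Finally, apply Korn's inequality
$\|\nabla v\|_{L^2}\le C\|\nabla v+\nabla v^{\mathrm T}\|_{L^2}$ to
$v=\chi\chi_Ru$, where $\chi_R$ is a cutoff at scale $R$. Since $u$ is bounded in
$\Omega$ and $\|\nabla\chi_R\|_{L^2}\le C$, letting $R\to\infty$ gives
$\nabla u\in L^2(\Omega)$.
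\end{proof}

\begin{proof}[Proof of Theorem \ref{t:liouville}]
The identity $\dv J=-\cP$ now holds on all of $\R^2$. By \eqref{flux0}, $\cP=0$.

For \eqref{NSF}, it follows from \eqref{nsfent} that $T$ is constant and that the
symmetric gradient of $u$ vanishes. So $u$ is a bounded rigid motion, and hence
constant. The momentum equation then gives $\nabla p=0$.

For \eqref{B}, $\cP(f)=0$ implies $f'f'_*=ff_*$ almost everywhere. Hence
$\xi\cdot\nabla f=0$. Let $h=f-M_\infty$ and $\tilde\xi=(\xi_1,\xi_2)$. Take a disc
$B\subset\R^2$ and a compact set $\mathsf K\subset\{\xi:\tilde\xi\ne0\}$. A line
$t\mapsto x+t\tilde\xi$ with $\xi\in\mathsf K$ spends a bounded time in $B$. So for
large $R$,
\[
R\int_{\mathsf K}\int_Bh^2\,dx\,d\xi
=\int_0^R\!\!\int_{\mathsf K}\int_Bh(x+t\tilde\xi,\xi)^2\,dx\,d\xi\,dt
\le C\int_{B_{CR}}\|h\|^2dx\le CR^{6/7},
\]
with $C$ independent of $R$. The last step uses $\|h\|\in L^{7/2}(\R^2)$. Letting
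$R\to\infty$ gives $h=0$.
\end{proof}

\appendix
\section{The local entropy identity}

We check that the $H$-theorem holds, with equality, in our class of solutions.

\begin{lemma}\label{l:H}
If $f\ge0$ solves \eqref{B} in an open set, then $\dv J(f|M)=-\cP(f)$ there in the
sense of distributions, for every constant Maxwellian $M$.
\end{lemma}

\begin{proof}
By the conservation laws we may take $M=\bar M$. For $0<t<\frac12$ let
$f_t=f+t\bar M$ and $h_t=f_t/\bar M$. Since $|\log h_t|\le|\log t|+h_t$, we have
$\|\bar M\log h_t\|\le C|\log t|$ locally uniformly in $x$. Also
\[
\xi\cdot\nabla f_t=Q(f_t,f_t)+tLf\in L^\infty_{\rm loc}(\bH').
\]
So $f_t$ is absolutely continuous along almost every characteristic. The chain rule
and the usual symmetrization give
\begin{equation}\label{Ht}
\dv J(f_t|\bar M)=-\cP(f_t)+O(t|\log t|).
\end{equation}
All the integrals converge absolutely, by the Cauchy--Schwarz inequality and
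$|\xi-\xi_*|\le\jb\xi\jb{\xi_*}$. As $t\to0$, $J(f_t|\bar M)\to J(f|\bar M)$ in
$L^1_{\rm loc}$ by dominated convergence.

The function $j(y,z)=(y-z)\log(y/z)$ is convex and homogeneous of degree one, and
hence subadditive. We have $f_tf_{t*}=ff_*+t\bar M\bar M_*A$ with
$A=f/\bar M+f_*/\bar M_*+t$. Moreover $j(A',A)\le(A+A')(|\log t|+A+A')$. Therefore
\[
\cP(f_t)\le\cP(f)+Ct|\log t| .
\]
Together with Fatou's lemma, this gives
$\int\varphi\,\cP(f_t)\to\int\varphi\,\cP(f)$ for every test function
$\varphi\ge0$. Passing to the limit in \eqref{Ht} proves the lemma.
\end{proof}

\end{document}
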